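\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[The characteristic polynomial of a random regular graph]{Maximum of the characteristic polynomial and sharp eigenvalue rigidity for random regular graphs}
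\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A_N$ be the adjacency matrix of a uniform random $d$-regular graph on $N$ vertices, with $d\ge3$ fixed. We prove that on any interval in the bulk of the spectrum, the maximum of $\log|\det(x-A_N)|$, centered by the Kesten--McKay potential, is
\[
(\sqrt2+o(1))\log N
\]
in probability, and that the largest deviation of the eigenvalue counting function is $(\sqrt2/\pi+o(1))\log N$. These are the values for the Gaussian orthogonal ensemble. The same holds for symmetrized sums of two or more random permutation matrices, in contrast with the case of a single permutation treated by Cook and Zeitouni. The proof reveals the edges one at a time and follows a scattering matrix indexed by the unpaired half-edges. It uses neither a local law nor a comparison with a Gaussian ensemble.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
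\tableofcontents

\section{Introduction}

Fix $d\ge3$ and put $q=d-1$. For large $N$ with $dN$ even, let $A_N$ be the adjacency matrix of a uniform random simple $d$-regular graph on $N$ vertices, with eigenvalues $\lambda_1\le\dots\le\lambda_N$. Their empirical distribution converges to the Kesten--McKay law $\mu_d$ \cite{McKay}, which has density
\[
\rho_d(x)=\frac{d\sqrt{4q-x^2}}{2\pi(d^2-x^2)},\qquad |x|\le2\sqrt q .
\]
We study the extreme values of the two random fields
\begin{align*}
X_N(x)&=\log|\det(x-A_N)|-N\int\log|x-y|\,d\mu_d(y),\\
Y_N(x)&=\pi\big(\#\{j:\lambda_j\le x\}-N\mu_d((-\infty,x])\big),
\end{align*}
which are the real and imaginary parts of the centered log-characteristic polynomial.

For even $d$, a closely related model is
\begin{equation}\label{perm}
A_N=\sum_{r=1}^{d/2}(P_r+P_r^T),
\end{equation}
where the $P_r$ are independent uniform permutation matrices. When $d=2$ the centering of $X_N$ vanishes on $[-2,2]$, and $|\det(2\cos t-A_N)|=|\det(e^{\ii t}-P_1)|^2$. This case was solved by Cook and Zeitouni.

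\begin{theorem}[\cite{CZ}]\label{thm:CZ}
For the model \eqref{perm} with $d=2$, $\sup_{|x|\le2}X_N(x)/\log N$ converges in probability to an explicit constant $2x_0\approx1.305$.
\end{theorem}

The constant $x_0$ reflects the Poisson statistics of the cycles of a permutation; see \cite{Lu} for a recent second-order refinement. Short cycles are Poissonian for every fixed $d$, and the global spectral fluctuations are then not Gaussian \cite{DJPP,CLZ}. It is therefore natural to ask whether an anomalous maximum is a general feature of bounded degree. We show that it disappears as soon as $d\ge3$.

\begin{theorem}[Main result]\label{thm:main}
Let $d\ge3$ and let $I\subset(-2\sqrt q,2\sqrt q)$ be a compact interval of positive length. Then each of
\[
\frac1{\log N}\sup_{x\in I}X_N(x),\qquad \frac1{\log N}\sup_{x\in I}Y_N(x),\qquad \frac1{\log N}\sup_{x\in I}(-Y_N(x))
\]
converges in probability to $\sqrt2$.
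\end{theorem}

Define $\gamma_j$ by $\mu_d((-\infty,\gamma_j])=j/N$. The statements on $Y_N$ determine exactly how far a bulk eigenvalue strays from its classical location.

\begin{cor}[Sharp rigidity]\label{cor:rig}
For $d\ge3$, $0<a<b<1$ and either choice of sign,
\[
\frac{N}{\log N}\max_{aN\le j\le bN}\pm\pi\rho_d(\gamma_j)(\lambda_j-\gamma_j)\longrightarrow\sqrt2\qquad\text{in probability.}
\]
\end{cor}

We work with the configuration model. That model is simple with probability bounded away from zero, and is then uniform \cite{Bollobas}, so the results pass to simple graphs. For even $d\ge4$ it is contiguous to \eqref{perm} \cite{GJKW}, so they hold for \eqref{perm} as well.

Theorem \ref{thm:main} is the leading order of the Fyodorov--Hiary--Keating prediction \cite{FHK} for random regular graphs. For the circular ensembles that prediction was established with increasing precision in \cite{ABB,PZ,CMN,PZ2}. For Hermitian matrices the leading order was found for the GUE in \cite{LP}, for unitarily invariant ensembles in \cite{CFLW}, and for Wigner matrices and $\beta$-ensembles by Bourgade, Lopatto and Zeitouni \cite{BLZ}; non-Hermitian i.i.d.\ matrices are treated in \cite{CL}. Our constant $\sqrt2$ is the one obtained in \cite{BLZ} for real symmetric Wigner matrices. By \eqref{bass} below, the first part of Theorem \ref{thm:main} also says that the reciprocal of the Ihara zeta function of the graph has maximum modulus $N^{\sqrt2+o(1)}$ on each closed arc of its critical circle that avoids the real axis.

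For regular graphs of fixed degree, local laws were proved by Bauerschmidt, Huang and Yau \cite{BHY} and by Huang and Yau \cite{HY}. Huang, McKenzie and Yau \cite{HMY} then obtained rigidity with the optimal exponent, which in the bulk reads $|\lambda_j-\gamma_j|\le N^{-1+\eps}$. To my knowledge this was the best available bound, and the order of the maximum of $X_N$ was not known for any fixed $d\ge3$. The results of \cite{HY,HMY} extend to the spectral edges, while ours do not. We also do not address the expected correction of order $\log\log N$.

There are three obstacles.
\begin{enumerate}[(a)]
\item The model has no explicit eigenvalue density, and it is too sparse for the moment matching with Gaussian divisible matrices used in \cite{BLZ}.
\item Local laws lose a factor $N^\eps$, whereas the quantity to be computed has size $\log N$.
\item On windows containing about $\log N$ eigenvalues, a deviation of order $\log N$ must be excluded at all locations at once. An exponential tail bound with an unspecified rate is not enough for this.
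\end{enumerate}

We deal with (a) and (b) by writing the determinant as a product of one factor per edge, in which each factor has a conditional variance that can be read off from a conservation law. This plays the role of the product formulas for the circular ensembles in \cite{KN,BHNY}. The underlying device, attaching an infinite tree to each unpaired half-edge, is the tree extension of \cite{BHY,HY}, and its scattering form is familiar from quantum graphs \cite{Smilansky}. Following it along a random process is in the spirit of the method of stochastic characteristics \cite{vSW}. For (c) we prove an inequality for random matchings (Proposition \ref{prop:last}), by an induction in which unfavorable edges are postponed.

\subsection{Organization of the paper}
Section \ref{sec:over} is an informal outline. Section \ref{sec:prelim} constructs the edge process and Section \ref{sec:stab} proves that it is stable. Section \ref{sec:lap} derives Laplace transform and tail estimates. The upper bound in Theorem \ref{thm:main} is proved in Section \ref{sec:upper}, and the lower bound in Sections \ref{sec:lower} and \ref{sec:late}.

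\subsection{Notation}
We put $M=dN$ and $\ell=\log N$, and take $N$ large. We write $f\ll g$ or $f=O(g)$ for $|f|\le Cg$, and $f\asymp g$ if $f\ll g\ll f$. Constants may depend on $d$ and $I$, and on other fixed parameters unless we say otherwise. A statement holds \emph{with overwhelming probability} (w.o.p.) if for every fixed $p$ it holds with probability at least $1-N^{-p}$ for large $N$; its implied constants may depend on $p$. The operator, Frobenius and trace norms are $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_*$. We write $\one$ for the all-ones vector, $\circ$ for the entrywise product, and $\bar K$ for the entrywise conjugate.

\section{Proof overview}\label{sec:over}

\subsection{One edge at a time}
Pair the $M$ half-edges in random order. When $k$ of them are still open, a $k\times k$ symmetric matrix $K$ records the weighted non-backtracking paths between them. Joining $i$ to $j$ multiplies the determinant by
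\[
D=(1-K_{ij})^2-K_{ii}K_{jj}.
\]
Conservation of flux shows that $\|K\|=O(1)$ deterministically, however close the spectral parameter is to the real axis. On the axis it also shows that a row of $K$ has norm about $1$ if its diagonal entry is small.

\subsection{Logarithmic correlations}
If the diagonal is negligible, then $\log D\approx-2K_{ij}$, and $\E|K_{ij}|^2\approx1/k$ for a random pair. Summing over $k$ gives variance $\log N$ for the real and imaginary parts. Their tails are Gaussian provided $k^{-1}\sum|K_{lm}|^4$ is small. In the time variable $\log(M/k)$ this quantity follows the equation $y'=-y(1-y)$, starting from $1/q$. For $d=2$ it sits at the unstable fixed point $1$, which accounts for the difference between Theorems \ref{thm:CZ} and \ref{thm:main}. For $d\ge3$ it tends to $0$.

The correlation between the increments at two energies $x,x'$ follows the same equation, starting at distance $\asymp|x-x'|$ from $1$. The two increments therefore decorrelate at $k\approx N|x-x'|$, as in a branching random walk.

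\subsection{The last edges}
Martingale estimates justify this picture down to $k\asymp\ell^{3/2}$. For the remaining edges we use the fact that, apart from noise and a quadratic term, $\sum_l|K_{ll}|$ cannot increase in a step. The quadratic term matters only when a diagonal entry is large, and such edges can be postponed to the end at bounded cost.

\section{Preliminaries}\label{sec:prelim}

\subsection{The non-backtracking determinant}
Let $V$ be the $M\times N$ incidence matrix between half-edges and vertices, and let $\Sigma=VV^T-I$. A perfect matching of the half-edges is identified with its permutation matrix $\Pi$. The configuration model is $A_N=V^T\Pi V$ with $\Pi$ uniform. From $\Pi^2=I$ and $V^TV=dI$ we get the Ihara--Bass formula
\begin{equation}\label{bass}
\begin{split}
\det(I-u\Pi\Sigma)&=\det(I+u\Pi)\det\big(I-uV^T(I+u\Pi)^{-1}\Pi V\big)\\
&=(1-u^2)^{M/2-N}\det\big((1+qu^2)I-uA_N\big).
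\end{split}
\end{equation}
The map $x(u)=u^{-1}+qu$ sends the half disc $\{|u|<q^{-1/2},\ \Im u>0\}$ conformally onto the lower half-plane. Integrating the Stieltjes transform $\int(x(u)-y)^{-1}d\mu_d(y)=u/(1-u^2)$ gives
\begin{equation}\label{KM}
\int\log(x(u)-y)\,d\mu_d(y)=-\log u-\tfrac{d-2}2\log(1-u^2).
\end{equation}
To remove the trivial eigenvector, set
\[
K_M(u)=u\big(\Sigma-\tfrac qM\one\one^T\big),\qquad h(u)=\log\det(I-\Pi K_M(u)),\qquad h(0)=0 .
\]
By \eqref{bass} and \eqref{KM}, on the half disc we have
\begin{equation}\label{hXY}
h(u)+\log(1-qu)=\sum_j\log(x(u)-\lambda_j)-N\int\log(x(u)-y)\,d\mu_d(y).
\end{equation}
In particular, if $x=2\sqrt q\cos\theta$ lies in a compact part of the bulk and is not an eigenvalue, then
\begin{equation}\label{bdry}
h(q^{-1/2}e^{\ii\theta})=X_N(x)+\ii Y_N(x)+O(1).
\end{equation}
We fix $c_0>0$, sufficiently small in terms of $d$ and $I$, and work in
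\[
\cU=\{|u|\le1/(2q)\}\cup\{|u|<q^{-1/2},\ |\Im u|\ge c_0\}.
\]
All estimates are uniform in $u\in\cU$.

\subsection{A conservation law}
For $\nu\in\R$, let $\cB=\cB_\nu$ be the class of complex symmetric matrices $K$, of any size, such that
\begin{equation}\label{ball}
\|Kv\|^2<\|v\|^2+2\nu\Im(v^*Kv)\qquad\text{for all }v\ne0 .
\end{equation}
Equivalently, $\|K-\ii\nu I\|<\sqrt{1+\nu^2}$. In each dimension $\cB$ is convex and contains $0$. It is closed under direct sums and under compression to real subspaces.

The matrix $K_M(u)$ is normal, with eigenvalues $qu$, $-u$ and $0$. Hence $K_M(u)\in\cB_\nu$, where $\nu=0$ if $|u|\le1/(2q)$, and $\nu=(q-1)/(2q\Im u)$ for the other $u\in\cU$. From now on $\nu=O(1)$, so that
\begin{equation}\label{row}
\|K\|\ll1,\qquad \|Ke_l\|^2\le1+2\nu\Im K_{ll}\qquad(K\in\cB).
\end{equation}

Let $J$ be a real symmetric involution and $K\in\cB$. The equation $Kv=Jv$ would give equality in \eqref{ball}, so $\det(I-JK)\ne0$. Let $L(J,K)$ be the logarithm of this determinant, continued from $0$ along the segment $tK$, $0\le t\le1$. It is holomorphic on $\cB$. Factoring $\det(I-tJK)$ into linear factors in $t$ shows that in dimension $n$,
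\begin{equation}\label{triv}
\Re\big(\zeta L(J,K)\big)\le C|\zeta|n\qquad\text{whenever }\Re\zeta\ge0 .
\end{equation}

\begin{lemma}\label{lem:schur}
Write $K\in\cB$ in blocks with respect to a real orthogonal decomposition, and let $J,J'$ be real symmetric involutions of the two summands. Then
\[
K/J:=K_{22}+K_{21}(J-K_{11})^{-1}K_{12}
\]
belongs to $\cB$, and $L(J\oplus J',K)=L(J,K_{11})+L(J',K/J)$.
\end{lemma}

\begin{proof}
Given $v_2\ne0$, put $v_1=(J-K_{11})^{-1}K_{12}v_2$. Then $K(v_1,v_2)=(Jv_1,(K/J)v_2)$. Since $\|Jv_1\|=\|v_1\|$ and $v_1^*Jv_1$ is real, the first components cancel from \eqref{ball}. So $K/J\in\cB$. By the Schur complement formula the two sides of the identity have the same exponential. They are continuous on $\cB$ and vanish at $K=0$.
\end{proof}

\subsection{The edge process}
Time is indexed by the number $k=M,M-2,\dots$ of open half-edges. At time $k$ we choose a uniform ordered pair $(i,j)$ of distinct open half-edges and join them. Let $\cF_k$ be generated by the choices made before this one, and let $\E_k$ be the corresponding conditional expectation. For any process, $\Delta$ denotes its value at time $k-2$ minus its value at time $k$.

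We define $K_k(u)\in\cB$ with $K_k(u)\one=0$, and numbers $h_k(u)$, starting from $K_M(u)$ and $h_M(u)=0$. Let $k\ge4$, $K=K_k(u)$ and $\cC=\{i,j\}$, and let $\cO$ consist of the other $n=k-2$ open half-edges. Write
\[
K=\begin{pmatrix}K_\cC&F^T\\F&K_\cO\end{pmatrix},\qquad F=(a\ \ b),\qquad J=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad G=(J-K_\cC)^{-1}.
\]
Apply Lemma \ref{lem:schur} first to the new edge, and then to the line spanned by $\one$, which every matching fixes. With $P=I-\one\one^T/n$, this produces
\begin{equation}\label{step}
\widehat K=K_\cO+FGF^T,\qquad w=\widehat K\one,\qquad K_{k-2}=P\widehat KP+\frac{Pww^TP}{n-\one^Tw},
\end{equation}
and $\Delta h=L(J,K_\cC)+L(1,\one^Tw/n)$. Lemma \ref{lem:schur} gives
\begin{equation}\label{split}
h(u)=h_k(u)+L(\Pi_k,K_k(u)),
\end{equation}
where, given $\cF_k$, $\Pi_k$ is a uniform matching of the open half-edges. Each $h_k$ is holomorphic in the interior of $\cU$, with $h_k(0)=0$, and $K_k(\bar u)=\bar K_k(u)$. We put $h_0=h$.

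Write $\alpha_l=K_{ll}$. A step is \emph{regular} if $|K_{ij}|+|\alpha_i\alpha_j|\le1/10$, and \emph{singular} otherwise. In every step $K_{k-2}-K_\cO$ has rank at most $5$, so \eqref{row} and \eqref{triv} give
\begin{equation}\label{always}
\|K_{k-2}-K_\cO\|_*\ll1,\qquad \Re(\zeta\Delta h)\le C|\zeta|\quad(\Re\zeta\ge0).
\end{equation}
In a regular step $D=(1-K_{ij})^2-\alpha_i\alpha_j$ satisfies $|D-1|\le1/3$, the number $L(J,K_\cC)$ is the principal logarithm of $D$, and
\begin{equation}\label{U}
U:=FGF^T=D^{-1}\big[(1-K_{ij})(ab^T+ba^T)+\alpha_jaa^T+\alpha_ibb^T\big].
\end{equation}
From $K\one=0$ we find $w=-FG\one$ and $\one^Tw=\one^TK_\cC G\one$. So in a regular step with $k$ large,
\begin{equation}\label{Eerr}
K_{k-2}=K_\cO+U+E,\qquad E=-\frac{\one w^T+w\one^T}n+E',\qquad \|w\|,\ |\one^Tw|\ll1,\quad\|E'\|_*\ll\frac1k .
\end{equation}
In particular $\|E\|_F\ll k^{-1/2}$, while $\tr E$ and the Euclidean norm of the diagonal of $E$ are $O(1/k)$. Also
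\begin{equation}\label{dh}
\Delta h=-2K_{ij}-K_{ij}^2-\alpha_i\alpha_j+O\big(|K_{ij}|^3+|K_{ij}\alpha_i\alpha_j|+|\alpha_i\alpha_j|^2+\|K_\cC\|/k\big).
\end{equation}

We will use the following averages constantly. If $Z$ is an $\cF_k$-measurable matrix with $\|Z\|\ll1$, and $f,g$ are $\cF_k$-measurable vectors with bounded entries, then
\begin{equation}\label{avg}
\E_k|Z_{ij}|^2\ll\frac1k,\qquad \E_kf_iZ_{ij}g_j\ll\frac1k,\qquad \E_k\alpha_jf_i\ll\frac{1+|\tr K|}k,\qquad \E_k\|a\circ b\|^2\ll\frac1k .
\end{equation}
Each follows by summing over all pairs $(i,j)$ and removing the terms $i=j$.

\subsection{A drift lemma}
Since $k$ decreases, ``$k>\vartheta$'' means that the stopping time $\vartheta$ has not yet occurred.

\begin{lemma}\label{lem:drift}
Let $(Z_k)$ be a real adapted process with $\Delta Z\le C$, let $\vartheta$ be a stopping time, and fix $\lambda>0$. Suppose that $Z_M\le t_0$, and that $\E_ke^{\lambda\Delta Z}\le1$ whenever $k>\vartheta$ and $Z_k\ge t_0$. Then
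\[
\pr\big(Z_k\ge t_0+t\text{ for some }k\ge\vartheta\big)\ll Me^{-\lambda t}.
\]
Moreover, $\E_ke^{\lambda\Delta Z}\le1$ holds for $Z_k\ge C_\lambda\beta$ in each of the following cases, where $\Xi$ and $H$ are bounded and $\E_k\Xi^2\ll\beta/k$:
\begin{enumerate}[(i)]
\item $\Delta Z\le\Xi$ and $\E_k\Xi\le(-cZ_k+C\beta)/k$;
\item $\Delta Z\le\Xi-H$ with $H\ge0$, $\E_kH\ge cZ_k/k$ and $\E_k\Xi\le C\beta/k$.
\end{enumerate}
\end{lemma}

\begin{proof}
During an excursion above $t_0$, $e^{\lambda Z}$ is a supermartingale which starts below $e^{\lambda(t_0+C)}$. Apply the maximal inequality and sum over the starting time. For (i) use $e^{\lambda\Xi}\le1+\lambda\Xi+C_\lambda\Xi^2$. For (ii) use also $2e^{\lambda(\Xi-H)}\le e^{2\lambda\Xi}+e^{-2\lambda H}$ and $e^{-2\lambda H}\le1-c_\lambda H$.
\end{proof}

\section{Stability of the edge process}\label{sec:stab}

Let $k_*=2\lceil\ell^{3/2}\rceil$. For $K=K_k(u)$ define
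\[
R=\sum_l|\alpha_l|^2,\qquad \psi_l=\sum_m|K_{lm}|^4,\qquad \Psi=\sum_l\psi_l ,
\]
and for $u,v\in\cU$ define
\[
\tau_k(u,v)=\frac1k\tr\big(K_k(u)K_k(v)\big),\qquad S_k=k(1-\tau_k(u,v)).
\]
At time $M$ we have
\begin{equation}\label{init}
R\ll1,\qquad\sum_l|\alpha_l|\ll1,\qquad \Psi\le\frac Mq+O(1),\qquad \tau_M(u,v)=quv\Big(1-\frac qM\Big).
\end{equation}
The hypothesis $d\ge3$ enters through the resulting bound $\Psi\le M/2+O(1)$.

\begin{prop}[Stability]\label{prop:stab}
Fix $\eta>0$ and let $u\in\cU$. W.o.p., for all $k\ge k_*$,
\begin{equation}\label{stab}
R\le\eta\ell,\qquad|\tr K|\le\eta\ell,\qquad\frac\Psi k\ll\Big(\frac kM\Big)^{1/10}+\frac\ell k,
\end{equation}
and at time $k_*$ we have $\sum_l|\alpha_l|\le\eta\ell$.
\end{prop}

\begin{prop}[Correlations]\label{prop:corr}
Fix $\gamma>0$, and let $u,v\in\cU$ satisfy $N|1-quv|\ge N^\gamma$. Put $\omega=1/S_M-1/M$. W.o.p., for all $k\ge k_*$,
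\begin{equation}\label{corr}
\tau_k(u,v)=\frac{k\omega}{1+k\omega}+O\big(\sqrt{\ell/k}+N^{-\gamma/2}\big).
\end{equation}
\end{prop}

Since $|\tau_M|\le1$ we have $\Re(1/S_M)\ge1/(2M)$. It follows that
\begin{equation}\label{omega}
\Re(1+k\omega)\ge\tfrac12,\qquad|1+k\omega|\asymp1+\frac k{|S_M|},\qquad|\omega|\ll\frac1{|S_M|},\qquad|S_M|\asymp N|1-quv|.
\end{equation}
So the main term in \eqref{corr} is both $O(k/|S_M|)$ and $1+O(|S_M|/k)$.

\subsection{One-step estimates}
For $0<\eps\le1$ let $\varphi_\eps(z)=\sqrt{\eps^2+|z|^2}-\eps$ and $\Gamma_\eps=\sum_l\varphi_\eps(\alpha_l)$. The gradient $g(z)=z/\sqrt{\eps^2+|z|^2}$ satisfies $|g|^2\le\min(1,2\varphi_\eps/\eps)$, and
\begin{equation}\label{taylor}
\varphi_\eps(z+y)\le\varphi_\eps(z)+\Re(\overline{g(z)}y)+\min(|y|^2/\eps,2|y|).
\end{equation}

\begin{lemma}\label{lem:one}
Suppose that
\begin{equation}\label{hyp}
k\ge k_*,\qquad R\le\ell,\qquad|\tr K|\le\ell .
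\end{equation}
Then the increments of $R$, $\tr K$, $\Psi$, $S$ and $\Gamma_\eps$ are $O(1)$, and the following hold with bounded variables $\Xi,H$.
\begin{enumerate}[(a)]
\item If $\Psi\le0.6k$, then $\Delta R\le\Xi-H$, where $H\ge0$, $\E_kH\gg R/k$, and $\E_k\Xi,\ \E_k\Xi^2\ll\ell^{3/4}/k$.
\item $\E_k\Delta\tr K=-\frac2k(1-\tau_k(u,u))\tr K+O(\frac{1+R}k)$ and $\E_k|\Delta\tr K|^2\ll\frac{1+R}k$.
\item If $\Psi\le0.6k$, then $\Delta\Psi\le\Xi$, where $\E_k\Xi\le(-2.4\Psi+C\ell)/k$ and $\E_k\Xi^2\ll(\Psi+\ell)/k$.
\item If \eqref{hyp} holds at both $u$ and $v$, then $\E_k\Delta S=-2S^2/k^2+O(\ell/k)$ and $\E_k|\Delta S|^2\ll|S|^2/k^2+\ell/k$.
\item $\Delta\Gamma_\eps\le\Xi$, where $\E_k\Xi\le(-1.5\,\Gamma_\eps+C\beta)/k$ and $\E_k\Xi^2\ll\beta/k$, with
\[
\beta=R+|\tr K|+\frac1\eps+\frac{R\Psi}{k\eps}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{row} and Schur's test, $K\circ K$ and $\Phi=K\circ\bar K\circ\bar K$ have bounded norm. Boundedness of the increments follows from this and \eqref{always}.

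Below, $\sigma$ denotes $|\alpha_i\alpha_j|+\|a\circ b\|$ plus the moduli of the $(i,j)$ and $(j,i)$ entries of $K$ and of the finitely many other bounded matrices that appear. We put $s=\sigma+|\alpha_i|+|\alpha_j|$; in (d) we include the same quantities at $v$. Both variables are bounded, and \eqref{avg} and \eqref{hyp} give
\begin{equation}\label{ssig}
\E_ks^2\ll\frac{1+R}k,\qquad\E_k\sigma^2\ll\frac1k+\frac{R^2}{k^2}\ll\frac{\ell^{1/2}}k,\qquad\E_ks\sigma\ll\frac{\ell^{3/4}}k .
\end{equation}
In a singular step $s\ge\sigma\gg1$. Each expansion below has bounded terms and an error $O(s\sigma)$ or $O(s^2)$, so it need only be checked in a regular step. There, by \eqref{U}, the diagonal of $U$ is
\begin{equation}\label{y}
y=2(1+O(\sigma))\,a\circ b+(1+O(\sigma))\,(\alpha_j\,a\circ a+\alpha_i\,b\circ b),
\end{equation}
and $G=J+JK_\cC J+O(s^2)$.

\smallskip
(a) Let $Z=K\diag(\bar\alpha)K$ and $\xi=(K\circ K)\bar\alpha$, so that $\|\xi\|^2\ll R$ and $\xi$ has bounded entries. From \eqref{y},
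\[
\|y\|^2\le|\alpha_j|^2\psi_i+|\alpha_i|^2\psi_j+O(s\sigma),\qquad
\sum_{l\in\cO}\bar\alpha_ly_l=2Z_{ij}+\alpha_j\xi_i+\alpha_i\xi_j+O(s\sigma).
\]
By \eqref{row}, $\psi_i\le1+C|\alpha_i|$, so $\psi_i$ may be replaced by $\psi_i'=\min(\psi_i,1)$ at a cost $O(s\sigma)$. The matrix $E$ changes $R$ by $O(\sqrt\ell/k)$. Hence $\Delta R\le\Xi-H$ with
\begin{align*}
H&=(1-\psi_i')|\alpha_j|^2+(1-\psi_j')|\alpha_i|^2,\\
\Xi&=2\Re(2Z_{ij}+\alpha_j\xi_i+\alpha_i\xi_j)+C(s\sigma+\sqrt\ell/k).
\end{align*}
We have $\E_kH\ge2R(k-1-\Psi)/k^2\gg R/k$. Also
\[
\E_k\alpha_j\xi_i\ll\frac{|\tr K|\sqrt{kR}+R}{k^2}\ll\frac{\ell^{3/4}}k,\qquad\E_k|\alpha_j\xi_i|^2\ll\frac{R^2}{k^2}.
\]
The other terms are covered by \eqref{avg} and \eqref{ssig}.

\smallskip
(b) Since $F^TF=(K^2)_\cC+O(s^2)$,
\[
\Delta\tr K=2(K^2)_{ij}-\alpha_i(1-(K^2)_{jj})-\alpha_j(1-(K^2)_{ii})+O(s^2+1/k).
\]
Now average over $(i,j)$.

\smallskip
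(c) Deleting rows and columns $i,j$ changes $\Psi$ by $-2\psi_i-2\psi_j+O(s^2)$. For any small fixed $\delta$,
\[
|z+z'|^4\le|z|^4+4\Re(|z|^2\bar zz')+C_\delta|z|^2|z'|^2+(1+\delta)|z'|^4 .
\]
Apply this with $z=K_{lm}$ and $z'=(U+E)_{lm}$, and sum over $l,m\in\cO$. Note that $\|U-ab^T-ba^T\|_F\ll s$.

Put $\chi=\sum_{l\in\cC}(\|\Phi Ke_l\|+\|\Phi e_l\|)$, so that $\E_k\chi^2\ll\Psi/k$. Using $\|\Phi\one\|^2\ll\Psi$ for the contribution of $E$, the linear term is
\[
8\Re(K\Phi K)_{ij}+O\big(s\chi+(1+\sqrt\Psi)/k\big).
\]
The quadratic term is $O(\sum_{l,m}|K_{lm}a_lb_m|^2+s^2+1/k)$, which has mean $O(\ell/k)$. The inequality $|z+z'|^4\le(1+\delta)(|z|^4+|z'|^4)+C_\delta|zz'|^2$, applied to $a_lb_m+b_la_m$, bounds the quartic term by $2.4\psi_i\psi_j+O(s^2+1/k)$. Let $\Xi$ be the sum of these bounds. Then $\E_k[2.4\psi_i\psi_j]\le1.5\Psi/k$, and the error in the linear term has mean at most $(0.1\Psi+C\ell)/k$. This gives the bound on $\E_k\Xi$. Every term has second moment $O((\Psi+\ell)/k)$.

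\smallskip
(d) Use primes for objects at $v$, and put $Q=KK'$. By \eqref{Eerr} and $K_{k-2}\one=0$, we have $\tr K_{k-2}K'_{k-2}=\tr\widehat K\widehat K'+O(1/k)$. Next,
\[
\tr\widehat K\widehat K'=\tr K_\cO K'_\cO+\tr GF^TK_\cO'F+\tr G'F'^TK_\cO F'+\tr GF^TF'G'F'^TF .
\]
Up to errors $O(s^2)$ we have $F^TF'=Q_\cC$ and $F^TK'_\cO F=(KK'K)_\cC-K_\cC Q_\cC^T-Q_\cC K_\cC$. To the same accuracy, therefore,
\begin{align*}
\tr K_\cO K'_\cO&=\tr Q-2Q_{ii}-2Q_{jj},\\
\tr GF^TK_\cO'F&=2(KK'K)_{ij}-2K_{ij}(Q_{ii}+Q_{jj})+\alpha_j(KK'K)_{ii}+\alpha_i(KK'K)_{jj},\\
\tr GF^TF'G'F'^TF&=2(1+K_{ij}+K'_{ij})Q_{ii}Q_{jj},
\end{align*}
and the remaining trace is symmetric to the second. Put $z_l=1-Q_{ll}$, so that $S=\sum z_l$. Then $\Delta S+2z_iz_j$ is $O(s+1/k)$, and by \eqref{avg} it has mean $O(\ell/k)$. Also $\E_kz_iz_j=S^2/k^2+O(1/k)$.

Finally, \eqref{row} gives $|Q_{ll}|\le1+t_l$ with $t_l=\nu\Im\alpha_l+\nu'\Im\alpha_l'$. Hence $|z_l|^2\le2\Re z_l+2t_l+t_l^2$. Summing gives $\sum|z_l|^2\ll|S|+\ell$, and the second moment bound follows.

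\smallskip
(e) Let $g_l=g(\alpha_l)$, $Z=K\diag(\bar g)K$ and $\xi=(K\circ K)\bar g$; the last has bounded entries. From \eqref{taylor}, \eqref{y} and $\|g\|^2\le2\Gamma_\eps/\eps$,
\begin{align*}
\Delta\Gamma_\eps\le{}&-\varphi_\eps(\alpha_i)-\varphi_\eps(\alpha_j)+\Re(2Z_{ij}+\alpha_j\xi_i+\alpha_i\xi_j)+Cs^2+\frac Ck\sqrt{\Gamma_\eps/\eps}\\
&+C\min\Big(1,\ \frac{\|a\circ b\|^2+|\alpha_j|^2\psi_i+|\alpha_i|^2\psi_j+k^{-2}}\eps\Big).
\end{align*}
The claim follows from \eqref{avg}, \eqref{ssig}, $\varphi_\eps(z)\le|z|$, and $C\sqrt{\Gamma_\eps/\eps}\le\Gamma_\eps/2+C^2/\eps$.
\end{proof}

\subsection{Proofs of Propositions \ref{prop:stab} and \ref{prop:corr}}

\emph{Step 1: correlations up to a stopping time.} We show that w.o.p.\ \eqref{corr} holds at every $k\ge k_*$ such that \eqref{hyp} held at $u$ and $v$ at all earlier times.

Let $y_k=1/k+1/|S_M|$, so that $|1/k+\omega|\asymp y_k$ by \eqref{omega}. Let $e_k=1/S_k-1/k-\omega$, so that $e_M=0$. Stop also when $|e_k|>|1/k+\omega|/2$. Until then $|S_k|\asymp1/y_k$ is large, and Lemma \ref{lem:one}(d) gives
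\[
\Delta e\ll y_k^2,\qquad\E_k\Delta e\ll\frac{\ell y_k^2}k+\frac{y_k}{k^2},\qquad\E_k|\Delta e|^2\ll\frac{y_k^2}{k^2}+\frac{\ell y_k^4}k .
\]
Up to time $k$, the drifts sum to $O(\ell k^{-2}+\ell^2|S_M|^{-2}+y_k/k)$, and the conditional variances sum to $O(y_k^2/k+\ell k^{-4}+\ell^2|S_M|^{-4})$. By Freedman's inequality \cite{Freedman}, a martingale with increments at most $\kappa$ and total conditional variance at most $\varsigma^2$ is w.o.p.\ $O(\varsigma\sqrt\ell+\kappa\ell)$. Thus w.o.p.
\[
|e_k|\ll y_k\big(\sqrt{\ell/k}+N^{-\gamma/2}\big)
\]
at all the times considered. This is $o(y_k)$, so the additional stop does not occur, and \eqref{corr} follows.

\smallskip
\emph{Step 2: proof of \eqref{stab}.} We may assume $\eta<1$. Fix $p$, then a large $\lambda$ depending on $p$ and $\eta$, and then a small $\eta_1\le\eta$ depending on $\lambda$ and $\eta$. On $\cU$ we have $|1-qu^2|\gg1$. So by \eqref{omega} there is $c_1>0$ such that, for $v=u$, the main term of \eqref{corr} has real part at most $1-2c_1$. Let $\vartheta$ be the first time at which $k=k_*$ or one of
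\begin{equation}\label{stops}
R\le\eta_1\ell,\qquad|\tr K|\le\eta\ell,\qquad\Psi\le0.6k,\qquad\Re\tau_k(u,u)\le1-c_1
\end{equation}
fails. We show that, outside an event of probability $O(N^{-p})$, all four still hold at $\vartheta$.

For the last one this is Step 1. For the first, use Lemma \ref{lem:one}(a) and Lemma \ref{lem:drift}(ii) with $\beta=\ell^{3/4}$, taking the exponent large in terms of $p$ and $\eta_1$.

For the second, Lemma \ref{lem:one}(b) shows that $Z=(1+|\tr K|^2)^{1/2}$ satisfies Lemma \ref{lem:drift}(i) with $\beta=\eta_1\ell$. Hence $Z\le C_\lambda\eta_1\ell+(p+1)\ell/\lambda\le\eta\ell$.

For the third, let $m_k=0.55k(k/M)^{1/10}$ and $Z=\Psi-m_k$. Then $Z_M<0$ by \eqref{init}, and $-\Delta m\le2.2m_k/k$. When $Z\ge0$, Lemma \ref{lem:one}(c) bounds $\Delta Z$ by a variable with mean at most $(-0.2\Psi+C\ell)/k$ and second moment $O((\Psi+\ell)/k)$. So for a small fixed $\lambda_0$ we have $\E_ke^{\lambda_0\Delta Z}\le1$ once $Z\ge C'\ell$. Lemma \ref{lem:drift} gives $\Psi\le m_k+O(\ell)$, which is less than $0.6k$.

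This proves \eqref{stab}. Combined with Step 1, it also proves Proposition \ref{prop:corr}.

\smallskip
\emph{Step 3: the diagonal at time $k_*$.} Let $\eps_k=\max((k/M)^{1/10},\eta\ell^{-1/2})$, and let $Z_k$ be $\Gamma_{\eps_k}$ evaluated at $K_k$. Stop when \eqref{stab} fails with a much smaller constant $\eta_2$ in place of $\eta$. Until then, the quantity $\beta$ in Lemma \ref{lem:one}(e) is $O_p(\eta_2\ell/\eta)$.

For $\eps'\le\eps$ we have $\varphi_{\eps'}\le(\eps/\eps')\varphi_\eps$. So the change of $\eps_k$ adds at most $(Z_k+C)/(4k)$ to $\Delta Z$, and $(Z_k/k)^2\le R/k$. Thus Lemma \ref{lem:drift}(i) applies. Choosing $\lambda$ large and then $\eta_2$ small gives $Z_{k_*}\le\eta\ell$ with probability $1-O(N^{-p})$. Then $\sum|\alpha_l|\le Z_{k_*}+k_*\eps_{k_*}\le4\eta\ell$, and $\eta$ was arbitrary. \qed

\section{Laplace transform and tail bounds}\label{sec:lap}

\subsection{One step at two points}

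\begin{lemma}\label{lem:lap}
Fix $\zeta,\zeta'$ with nonnegative real parts. If \eqref{hyp} holds at $u$ and $v$, then
\begin{multline*}
\log\E_k\exp\Re\big(\zeta\Delta h(u)+\zeta'\Delta h(v)\big)\\
=\frac1k\Big(|\zeta|^2\tau_k(u,\bar u)+|\zeta'|^2\tau_k(v,\bar v)+2\Re\big(\zeta\overline{\zeta'}\tau_k(u,\bar v)\big)+O(\Upsilon_k)\Big),
\end{multline*}
where
\[
\Upsilon_k=|\tau_k(u,u)|+|\tau_k(u,v)|+|\tau_k(v,v)|+\sqrt{\frac{\Psi(u)+\Psi(v)}k}+\frac{\ell^2}k+\frac\ell{\sqrt k}.
\]
\end{lemma}

\begin{proof}
The probability that the step is singular at a given point is
\begin{equation}\label{sing}
O\big(\E_k|K_{ij}|^4+\E_k|\alpha_i\alpha_j|^2\big)=O\big((\Psi+\ell^2)/k^2\big).
\end{equation}
On that event the exponential is bounded, by \eqref{always}. Otherwise we use \eqref{dh}. Since $K\one=0$, we have $\E_kK_{ij}\ll\ell/k^2$. Moreover
\[
\E_k\alpha_i\alpha_j\ll\frac{\ell^2}{k^2},\qquad\E_k|K_{ij}|^3\ll\frac{\sqrt{\Psi/k}}k,\qquad\E_k|K_{ij}\alpha_i\alpha_j|\ll\frac\ell{k^{3/2}},
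\]
and $\E_kK_{ij}(u)K_{ij}(v)=\tau_k(u,v)/k+O(\ell/k^2)$, with the same formula for conjugate points. Expanding the exponential to second order gives
\[
1+\E_k|W|^2+\Re\E_kW^2+O(\Upsilon_k/k),\qquad W=\zeta K_{ij}(u)+\zeta'K_{ij}(v),
\]
and the claim follows.
\end{proof}

\subsection{The last edges}
The next inequality holds for every matrix in $\cB$, with no smallness assumption on its entries.

\begin{prop}\label{prop:last}
Fix $\zeta$ with $\Re\zeta\ge0$. Let $K\in\cB$ have even size $k\ge2$, and let $\Pi$ be a uniform matching. Then
\[
\E\exp\Re\big(\zeta L(\Pi,K)\big)\le\exp\Big(C\sum_l|K_{ll}|+C\sqrt k\log k\Big).
\]
\end{prop}

\begin{proof}
Fix $\eps=k^{-1/2}$. For $K\in\cB$ of even size $n\le k$, let $\mathcal M(K)$ be the expectation in question, and let $t=\sum_l(\eps^2+|\alpha_l|^2)^{1/2}$. By \eqref{triv}, there is $C_0\ge1$ with $\Re(\zeta L)\le C_0n$ in dimension $n$. We will choose $C_1$ large, then $\delta$ small, and put $\Lambda=8C_0/\delta$. Let
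\[
\mathcal V(t,n)=\frac{\Lambda tn}{n+C_1t}.
\]
We prove by induction on $n$ that
\begin{equation}\label{ind}
\log\mathcal M(K)\le\mathcal V(t,n)+C_2\sum_{m\le n}\frac1{m\eps}.
\end{equation}
This suffices, since $\mathcal V\le\Lambda t$ and $t\le\sum|\alpha_l|+\sqrt k$.

If $n=2$, then \eqref{ind} holds for large $C_2$. If $t\ge n/C_1$, then $\mathcal V\ge\Lambda n/(2C_1)\ge C_0n$, and it holds again. So assume that $n\ge4$ and $t<n/C_1$. The function $\mathcal V$ is jointly concave, and at our point
\begin{equation}\label{Vder}
\frac\Lambda4\le\partial_t\mathcal V\le\Lambda,\qquad\partial_n\mathcal V\ge\frac{\Lambda C_1}4\Big(\frac tn\Big)^2 .
\end{equation}

\emph{Case 1: $|\alpha_i|\ge\delta$ for some $i$.} Condition on the partner $j$ of $i$, and write $\Pi=J\oplus\Pi'$. Apply Lemma \ref{lem:schur} with the edge $\{i,j\}$ taken last:
\[
\Re\big(\zeta L(\Pi,K)\big)=\Re\big(\zeta L(\Pi',K_\cO)+\zeta L(J,K/\Pi')\big)\le\Re\big(\zeta L(\Pi',K_\cO)\big)+2C_0 .
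\]
Passing from $K$ to $K_\cO\in\cB$ lowers $t$ by at least $\delta$, so it lowers $\mathcal V$ by at least $\Lambda\delta/4=2C_0$. Thus \eqref{ind} follows from the induction hypothesis.

\emph{Case 2: $|\alpha_l|<\delta$ for all $l$.} Choose a uniform pair $(i,j)$, so that
\[
\mathcal M(K)=\E\big[e^{\Re(\zeta L(J,K_\cC))}\mathcal M(\widehat K)\big],\qquad\widehat K=K/J .
\]
Let $\hat t$ be the value of $t$ for $\widehat K$. We always have $\hat t-t\ll1$. The event $|K_{ij}|>\delta$ has probability $O(\delta^{-2}/n)$. Off this event the step is regular, and we set
\[
\Theta=|\alpha_i\alpha_j|+|K_{ij}|(|\alpha_i|+|\alpha_j|)\le3\delta^2 ;
\]
on the event we set $\Theta=0$. By \eqref{row}, the last two terms of \eqref{U} add to the diagonal a vector whose entries have total modulus at most
\[
\frac{|\alpha_j|\|a\|^2+|\alpha_i|\|b\|^2}{|D|}\le|\alpha_i|+|\alpha_j|+C\Theta .
\]
Deleting $i$ and $j$ lowers $t$ by at least $|\alpha_i|+|\alpha_j|$. To the first term of \eqref{U} we apply \eqref{taylor}. With $Z=K\diag(\bar g)K$ as in Lemma \ref{lem:one}(e), this gives
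\[
\hat t-t\le C\Theta+2\Re Z_{ij}+C\big(|Z_{ij}|^2+|K_{ij}|^2\big)+C\min(1,\|a\circ b\|^2/\eps).
\]
Also $L(J,K_\cC)=-2K_{ij}+O(|K_{ij}|^2+\Theta)$. By concavity, \eqref{Vder} and \eqref{avg}, in all cases
\[
\Re\big(\zeta L(J,K_\cC)\big)+\mathcal V(\hat t,n-2)-\mathcal V(t,n)\le-\frac{\Lambda C_1}2\Big(\frac tn\Big)^2+C_3\Lambda\Theta+\Xi .
\]
Here $C_3$ does not depend on $C_1$ or $\delta$. The variable $\Xi$, which includes a multiple of the indicator of $|K_{ij}|>\delta$, satisfies $|\Xi|\le C_\delta$ and $\E\Xi,\ \E\Xi^2\le C_\delta/(n\eps)$.

The rows of $K$ have bounded norm, so $\E\Theta\ll(t/n)^2+(t/n)n^{-1/2}\ll(t/n)^2+1/n$. For small $\delta$ we have $2C_3\Lambda\Theta\le1$. Hence
\[
\E e^{C_3\Lambda\Theta+\Xi}\le\tfrac12\E e^{2C_3\Lambda\Theta}+\tfrac12\E e^{2\Xi}\le1+C_4\Lambda\Big(\frac tn\Big)^2+\frac{C_\delta'}{n\eps},
\]
where $C_4$ does not depend on $C_1$ or $\delta$. Taking $C_1=2C_4$ and $C_2\ge C'_\delta$ closes the induction.
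\end{proof}

\subsection{The upper tail}

\begin{cor}\label{cor:tail}
Fix $\delta,p>0$ and $\zeta$ with $\Re\zeta\ge0$. For large $N$, uniformly in $u\in\cU$, $t\in\R$, and $k\ge k_*$ or $k=0$,
\[
\pr\big(\Re(\zeta h_k(u))\ge t\big)\le N^{-p}+N^{|\zeta|^2/2+\delta}e^{-t}.
\]
Moreover $\Re(\zeta h_k(u))\le CN$ deterministically.
\end{cor}

\begin{proof}
Stop the process when \eqref{stab} with $\eta=1$ fails, or \eqref{corr} with $v=u$ and $\gamma=1/2$ fails. Until then, Lemma \ref{lem:lap} applies with $v=u$ and $\zeta'=0$, and \eqref{row} gives $\tau_k(u,\bar u)\le1+O(\ell/k)$. Also
\[
\Upsilon_k\ll(k/M)^{1/20}+\ell^2/k+\ell/\sqrt k+N^{-1/4}.
\]
Summing over even $k\ge k_*$, the stopped process satisfies
\[
\E\exp\Re(\zeta h_k)\le\exp\big(|\zeta|^2\ell/2+O(\sqrt\ell)\big).
\]
W.o.p.\ no stop occurs, so Markov's inequality gives the claim for $k\ge k_*$.

For $k=0$, use \eqref{split} at time $k_*$. On the event $\sum|\alpha_l|\le\eta\ell$ of Proposition \ref{prop:stab}, Proposition \ref{prop:last} shows that the last edges multiply the expectation by at most $N^{C\eta+o(1)}$. Take $\eta$ small. The deterministic bound follows from \eqref{triv} and \eqref{always}.
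\end{proof}

\section{Proof of Theorem \ref{thm:main} (upper bound)}\label{sec:upper}

\begin{theorem}\label{thm:upper}
For each $\eps>0$, with probability $1-o(1)$, both $\sup_IX_N$ and $\sup_I|Y_N|$ are at most $(\sqrt2+\eps)\ell+O(1)$.
\end{theorem}

\begin{proof}
Put $t=(\sqrt2+\eps)\ell$. We use Corollary \ref{cor:tail} with $|\zeta|=\sqrt2$, $\delta=\eps/4$ and $p=4$; we may assume $\eps<1$.

Choose $O(N)$ transcendental points, spaced at most $1/N$ apart and extending just beyond both ends of $I$. None of them is an eigenvalue of an integer matrix. Letting $u$ approach the critical circle and using \eqref{bdry} with $\zeta=\pm\ii\sqrt2$, we get $\pr(|Y_N(x)|>t+C)\ll N^{-1-\eps}$ at each point. A union bound and the monotonicity of the counting function give the bound on $Y_N$.

For $x\in I$, define $u_x$ in the half disc by $x(u_x)=x-\ii/N$. It lies at distance $\asymp1/N$ from the critical circle. Since $|x-\lambda_j|\le|x(u_x)-\lambda_j|$, formulas \eqref{KM} and \eqref{hXY} give $X_N(x)\le\Re h(u_x)+O(1)$.

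Let $\mathcal D=\{u\in\cU:|u|\ge q^{-1/2}-C/N\}$. If $\Re h(u_x)\ge t+1$ for some $x\in I$, then the mean value property on a disc of radius $c/N$ shows that the area integral of $(\Re h-t)_+$ over $\mathcal D$ is $\gg N^{-2}$. But $\mathcal D$ has area $O(1/N)$, and $\E(\Re h(u)-t)_+\ll N^{-1-\eps}$ by Corollary \ref{cor:tail}. So this event has probability $O(N^{-\eps})$.
\end{proof}

\section{Lower bound: Early and middle generations}\label{sec:lower}

Fix $\zeta_0\in\{1,\ii,-\ii\}$, and write $f_k=\Re(\zeta_0h_k)$ and $f=f_0$. Let $\mathcal I\subset(0,\pi)$ be the interval of angles corresponding to $I$, and let $\mathcal I'$ be its middle half. By \eqref{bdry}, the following completes the proof of Theorem \ref{thm:main}.

\begin{theorem}\label{thm:lower}
For each $\eps>0$, with probability $1-o(1)$,
\[
\sup_{\theta\in\mathcal I}f(q^{-1/2}e^{\ii\theta})\ge(\sqrt2-\eps)\ell .
\]
\end{theorem}

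Fix a large integer $B$ and $a\in(1,\sqrt2)$. Put
\[
\gamma=\frac1B,\qquad\kappa=\frac\gamma4\Big(1-\frac{a^2}2\Big),\qquad\varrho=1-N^{-1+\gamma},\qquad u_\theta=\varrho\,q^{-1/2}e^{\ii\theta},
\]
and let $k_r$ be an even integer closest to $N^{1-r\gamma}$. The times $k_1$ and $k_{B-2}$ divide the process into three periods.

\begin{prop}[Early generations]\label{prop:early}
There is a deterministic set $\cT\subset\mathcal I'$ of $\asymp N$ points, spaced $1/N$ apart, such that with probability $1-o(1)$ the set
\[
\cT_1=\{\theta\in\cT:f_{k_1}(u_\theta)\ge-\gamma\ell\}
\]
contains at least half of $\cT$.
\end{prop}

\begin{prop}[Middle generations]\label{prop:middle}
With probability $1-o(1)$, some $\theta\in\cT_1$ satisfies
\[
f_{k_{B-2}}(u_\theta)-f_{k_1}(u_\theta)\ge(B-3)(a\gamma-\kappa)\ell-1 .
\]
\end{prop}

\begin{prop}[Late generations]\label{prop:late}
If $\theta\in\cT$ is $\cF_{k_{B-2}}$-measurable, then $|h(u_\theta)-h_{k_{B-2}}(u_\theta)|\le C\gamma\ell$ with probability $1-o(1)$, where $C$ does not depend on $\gamma$.
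\end{prop}

We use the fixed star-shaped domain
\[
\Omega=\{|u|<1/(2q)\}\cup\{re^{\ii\theta}:0<r<q^{-1/2},\ \theta\in\operatorname{int}\mathcal I\}.
\]
Let $\mathcal A$ be its outer arc, and let $\mathsf m$ be harmonic measure on $\partial\Omega$ seen from $0$. By our choice of $c_0$, $\overline\Omega\setminus\mathcal A\subset\cU$, and $\varrho\overline\Omega$ lies in the interior of $\cU$.

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Let $\theta$ maximize $f_{k_{B-2}}(u_\theta)$ over $\cT$. If $B$ is large and $a$ is close to $\sqrt2$, the three propositions give $f(u_\theta)\ge(\sqrt2-\eps/2)\ell$ with probability $1-o(1)$.

The function $f$ is harmonic and bounded above in $\Omega$. A conformal map of $\Omega$ onto the disc extends analytically across the interior of $\mathcal A$. So on $\partial\Omega\setminus\mathcal A$, harmonic measure seen from $u_\theta$ is at most $C(1-\varrho)\mathsf m$. Thus
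\[
f(u_\theta)\le\Big(\sup_{\mathcal A}f\Big)_++CN^{-1+\gamma}\int_{\partial\Omega\setminus\mathcal A}f_+\,d\mathsf m .
\]
The integral has mean $O(\ell)$ by Corollary \ref{cor:tail}, so the last term tends to $0$ in probability.
\end{proof}

\subsection{Early generations: Many survivors}
As in \cite{CZ}, we combine an upper bound with the fact that the field has average zero.

\begin{proof}[Proof of Proposition \ref{prop:early}]
Corollary \ref{cor:tail}, with $\zeta$ an arbitrarily small positive multiple of $\zeta_0$, shows that $\E(f_{k_1}(u))_+=o(\ell)$ uniformly on $\cU$. Since
\[
\int f_{k_1}(\varrho u)\,d\mathsf m(u)=f_{k_1}(0)=0,
\]
we get $\E\int(f_{k_1}(\varrho u))_-\,d\mathsf m(u)=o(\ell)$. On the part of $\mathcal A$ corresponding to $\mathcal I'$, the density of $\mathsf m$ is bounded below. Hence $\E\int_{\mathcal I'}(f_{k_1}(u_\theta))_-\,d\theta=o(\ell)$. By averaging over translates of the grid, there is $\cT$ over which $\E(f_{k_1}(u_\theta))_-$ has average $o(\ell)$. Markov's inequality finishes the proof.
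\end{proof}

\subsection{Middle generations: The second moment}
We use a truncated second moment argument on finitely many scales; compare \cite{Kistler,Berestycki}.

\begin{proof}[Proof of Proposition \ref{prop:middle}]
Let $\vartheta$ be the first time $k\ge k_*$ at which \eqref{stab} with $\eta=1$, or \eqref{corr}, fails for a point or pair of points among $\{u_\theta,\bar u_\theta:\theta\in\cT\}$. Put $\vartheta=0$ if there is no such time. All these pairs satisfy $N|1-quv|\ge N^\gamma$, so with suitable implied constants $\pr(\vartheta=0)\to1$.

For $1\le r\le B-3$, let $F_r(\theta)$ and $V_r$ be the sums of $\Delta f(u_\theta)$ and of $2/k$ over the times $k_{r+1}<k\le k_r$ with $k>\vartheta$. Then $V_r\le\gamma\ell+o(1)$, and $V_r=\gamma\ell+o(1)$ if $\vartheta=0$. At these times, \eqref{stab}, \eqref{corr} and \eqref{omega} give, for some $c>0$,
\[
\Upsilon_k\ll N^{-c},\qquad\tau_k(u_\theta,\bar u_\theta)=1+O(N^{-c}).
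\]
They also give $\tau_k(u_\theta,\bar u_{\theta'})\ll N^{-c}$ if
\begin{equation}\label{sep}
|\theta-\theta'|\ge N^{-r\gamma+\kappa}.
\end{equation}
By Lemma \ref{lem:lap}, for each fixed $a'>0$,
\begin{equation}\label{mgf1}
\E_{k_r}\exp\big(a'F_r(\theta)-a'^2V_r/2\big)=1+o(1),
\end{equation}
and under \eqref{sep},
\begin{equation}\label{mgf2}
\E_{k_r}\exp\big(aF_r(\theta)+aF_r(\theta')-a^2V_r\big)=1+o(1).
\end{equation}
The errors are deterministic and uniform in $\theta,\theta'$. Define
\[
W_r(\theta)=\exp\big(aF_r(\theta)-a^2V_r/2\big)\,1\{|F_r(\theta)-aV_r|\le\kappa\ell\},\qquad W(\theta)=\prod_{r=1}^{B-3}W_r(\theta).
\]
By \eqref{mgf1} with $a'=a\pm\kappa$, the truncation changes the conditional mean by $O(N^{-\kappa^2/2})$. Hence $\E_{k_r}W_r(\theta)=1+o(1)$, and $\E_{k_1}W(\theta)=1+o(1)$. Also
\[
W_r(\theta)\ll N^{a^2\gamma/2+2\kappa}=N^{\gamma-2\kappa}.
\]

If \eqref{sep} holds for $r=1$, then it holds for all $r$, and \eqref{mgf2} gives $\E_{k_1}W(\theta)W(\theta')\le1+o(1)$. Otherwise let $r$ be the largest index for which it fails. Use the pointwise bound on one factor in each of the first $r$ blocks, and \eqref{mgf2} in the others. This gives $\E_{k_1}W(\theta)W(\theta')\ll N^{r(\gamma-2\kappa)}$. There are $O(N^{2-r\gamma+\kappa})$ such pairs, so all these pairs together contribute $O(N^{2-\kappa})$.

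The set $\cT_1$ is $\cF_{k_1}$-measurable. When $|\cT_1|\ge|\cT|/2$, the average of $W$ over $\cT_1$ therefore has conditional mean $1+o(1)$ and conditional variance $o(1)$. So with probability $1-o(1)$, both $\vartheta=0$ and $W(\theta)>0$ for some $\theta\in\cT_1$. Any such $\theta$ has the required property.
\end{proof}

\section{Lower bound: Late generations}\label{sec:late}

We must rule out a nearly vanishing factor $D$ among the remaining edges. Since $u_\theta$ lies inside the critical circle, the rows of $K$ become small once $k$ falls below $N^\gamma$. We show that they stay small.

\begin{lemma}\label{lem:small}
Let $\tau=\tau_k(u,\bar u)=\|K\|_F^2/k$. If $k$ is larger than a constant, then
\[
\E_k\tau_{k-2}(u,\bar u)\le\tau\big(1+C\sqrt\tau/k+C/k^2\big).
\]
\end{lemma}

\begin{proof}
Let $r_l=\|Ke_l\|^2$, so that $|K_{lm}|^2\le\min(r_l,r_m)$ and $|(\bar KK)_{lm}|^2\le r_lr_m$. We claim that
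\begin{equation}\label{frob}
\|K_{k-2}\|_F^2\le\|K\|_F^2-r_i-r_j+4\Re(K\bar KK)_{ij}+C\Big(r_i\sqrt{r_j}+r_j\sqrt{r_i}+\frac{r_i+r_j}k\Big).
\end{equation}
In a singular step $r_i,r_j\gg1$, and this follows from \eqref{always}. In a regular step we have $\|K_\cO\|_F^2\le\|K\|_F^2-r_i-r_j$, while \eqref{U} gives $\|U\|_F^2\ll r_ir_j$ and
\[
\tr(\bar K_\cO U)=2(K\bar KK)_{ij}+O\big(r_i\sqrt{r_j}+r_j\sqrt{r_i}\big).
\]
By \eqref{step}, $\|K_{k-2}\|_F^2\le\|\widehat K\|_F^2+C\|w\|^2/k$, and $\|w\|^2\ll r_i+r_j$. This proves \eqref{frob}.

Now average. The first three terms have mean $(k-2)\tau$. Since $K\one=0$,
\[
\E_k(K\bar KK)_{ij}=-\frac{\tr(K\bar KK)}{k(k-1)}\ll\frac\tau k .
\]
The last term of \eqref{frob} has mean $O(\tau^{3/2}+\tau/k)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:late}]
Work at $u=u_\theta$, conditionally on $\cF_{k_{B-2}}$, with $\vartheta$ as in the previous section. Let $k'$ and $k''$ be even integers closest to $N^{\gamma/2}$ and $N^{\gamma/20}$.

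Consider the times $k''<k\le k_{B-2}$ with $k>\vartheta$. By \eqref{sing} and \eqref{stab}, the probability that any of these steps is singular is $o(1)$. By \eqref{dh} and the estimates in the proof of Lemma \ref{lem:lap}, the increment $\Delta h$, restricted to regular steps, has conditional mean and second moment $O(1/k)$. For large $N$ the implied constants do not depend on $\gamma$. The means sum to $O(\gamma\ell)$, and so do the variances. By Chebyshev's inequality, with probability $1-o(1)$,
\begin{equation}\label{late1}
|h_{k''}(u)-h_{k_{B-2}}(u)|\le C\gamma\ell .
\end{equation}

If $\vartheta<k'$, then \eqref{corr} gives $\tau_{k'}(u,\bar u)\le N^{-\gamma/5}$. From time $k'$ on, stop when $\tau_k(u,\bar u)$ exceeds $N^{-\gamma/6}$. Until then, the product of the factors in Lemma \ref{lem:small} is $1+o(1)$. By Markov's inequality the stop occurs by time $k''$ with probability $O(N^{-\gamma/30})$. Otherwise
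\[
\|K_{k''}\|_*\le\sqrt{k''}\,\|K_{k''}\|_F\le k''N^{-\gamma/12}=o(1),
\]
and so $L(\Pi_{k''},K_{k''})=o(1)$ for every matching. Together with \eqref{split} and \eqref{late1}, this proves the proposition.
\end{proof}

This completes the proof of Theorem \ref{thm:main}.

\begin{proof}[Proof of Corollary \ref{cor:rig}]
Write $F(x)=\mu_d((-\infty,x])$. Apply the upper bound on $|Y_N|$ on an interval slightly larger than $F^{-1}([a,b])$. With probability $1-o(1)$, it gives $\lambda_j-\gamma_j\ll\ell/N$ for all $aN\le j\le bN$. Hence
\[
\pi N\rho_d(\gamma_j)(\gamma_j-\lambda_j)=\pi\big(j-NF(\lambda_j)\big)+o(1).
\]
The number $\pi(j-NF(\lambda_j))$ lies between $Y_N(\lambda_j-)$ and $Y_N(\lambda_j)$, which gives the upper bounds.

Conversely, let $x$ lie in a slightly smaller interval, and let $j=\#\{i:\lambda_i\le x\}$. Then $j,j+1\in[aN,bN]$, and
\[
\pi\big(j-NF(\lambda_j)\big)\ge Y_N(x),\qquad\pi\big(j+1-NF(\lambda_{j+1})\big)\le Y_N(x)+\pi .
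\]
The lower bounds now follow from Theorem \ref{thm:main}.
\end{proof}

\end{document}
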